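\documentclass[reqno]{amsart}
\usepackage[a4paper,top=26mm,bottom=26mm,left=26mm,right=26mm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\e}{\mathrm{e}}
\newcommand{\ri}{\mathrm{i}}
\newcommand{\ve}{\varepsilon}
\newcommand{\sX}{\mathsf{X}}
\newcommand{\sY}{\mathsf{Y}}
\newcommand{\sZ}{\mathsf{Z}}
\newcommand{\sP}{\mathsf{P}}
\newcommand{\sK}{\mathsf{K}}
\newcommand{\st}{\mathsf{t}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cL}{\mathcal{L}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\spr}{spr}
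\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title[Zamolodchikov model and quantum dimers]
{Zamolodchikov model and quantum dimers:\\ a proof of Baxter's formula}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We prove Baxter's formula for the partition function per site $\kappa$ of the
Zamolodchikov model, the two-state model on the cubic lattice defined by the first
solution of the tetrahedron equation.
For every spherical triangle of spectral parameters, the largest modulus of an eigenvalue
of the $L\times M$ layer transfer matrix is $\kappa^{LM}\e^{O(L+M)}$.
We make no analyticity assumption and no hypothesis on Bethe roots, and the boundary
conditions are not modified.
The upper bound comes from the maximum principle.
For the lower bound we construct an extremal eigenvector of the quantum dimer
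Hamiltonians of the square quiver at $q^2=-1$.
\end{abstract}

\maketitle

\section{Introduction}

The tetrahedron equation
\[
R_{124}R_{135}R_{236}R_{456}=R_{456}R_{236}R_{135}R_{124}
\]
makes the layer transfer matrices of a model on the cubic lattice commute \cite{Z80,BS82}.
Its first solution was proposed by Zamolodchikov \cite{Z80,Z81} and verified by Baxter \cite{B83}.
It has two spin states and depends on the angles $\theta_1,\theta_2,\theta_3$ of a spherical triangle.
It was extended to $N$ states in \cite{BB92}, put in vertex form in \cite{SMS96},
and written as a product of four quantum dilogarithms in \cite{S99}.
Inoue, Kuniba and Terashima \cite{IKT24} derived the last form from four mutations of the square quiver.
This places the Zamolodchikov model within the theory of quantum cluster algebras.

The first thing one asks of such a solution is the partition function per site $\kappa$.
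Baxter announced the answer in 1984 and derived it in detail in 1986 \cite{B84,B86}.
Let $a_1,a_2,a_3$ be the sides of the triangle, and put
$\beta_0=\pi-\frac12(a_1+a_2+a_3)$ and $\beta_j=\pi-\beta_0-a_j$ for $j=1,2,3$.
In the normalization of Section \ref{ss:w}, his formula is equivalent to
\begin{equation}\label{kap}
\log\kappa=\log 2-\frac12\log\sin a_3
+\frac1{2\pi}\sum_{j=0}^3\bigl(2\cL(\beta_j)+\beta_j\log\sin\beta_j\bigr),
\qquad
\cL(\beta)=-\int_0^\beta\log|2\sin t|\,dt .
\end{equation}
The derivation changes the boundary conditions, obtains functional relations for the leading
eigenvalue from symmetries, and solves them under an analyticity assumption.
The result has numerical support \cite{BF85}, and the method was later applied to other models
\cite{BB93,BKMS25}.
Its assumptions are not harmless, however.
The same method predicts a formula for a lattice with finitely many layers, and Boos and Mangazeev
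\cite{BM01} found that prediction to be wrong for three layers.
Sergeev \cite{S04,S05} related $\kappa$ to the integrals of motion and described the ground state
on the basis of numerical tests and conjectures.
The Boltzmann weights are not positive, so the usual tools of statistical mechanics do not apply.
We know of no earlier proof of \eqref{kap}, or even of the existence of the limit.

The objective of this paper is to prove Baxter's formula.
Let $T_{L,M}$ be the transfer matrix of a periodic $L\times M$ layer, and let $\spr$ denote the
spectral radius. Our main result, Theorem \ref{th:main}, states that for every spherical triangle
\begin{equation}\label{intro}
\log\spr T_{L,M}=LM\log\kappa+O(L+M),
\end{equation}
with no restriction on the ratio $L/M$.
Corollary \ref{co:Z} gives the corresponding statements for partition functions.
In particular, at the isotropic point the periodic $L\times M\times K$ partition function is positive,
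and its $LMK$-th root tends to $2^{3/4}\e^{2\mathrm{G}/\pi}$ as $L,M,K\to\infty$ in any manner.
Here $\mathrm{G}$ is Catalan's constant.

The proof starts from Baxter's factorization of the transfer matrix, which we write as
$T=Q(z^*)^\dagger Q(z)$ with $z,z^*$ in the upper half-plane.
For real $z$, the matrix $Q(z)$ is a multiple of an isometry up to boundary effects.
The maximum principle then gives the upper bound in \eqref{intro}.
The main difficulty is to show that this bound is attained.
We do not solve Bethe equations. Instead we cut the layer open, construct a distinguished
eigenvector of the open integrals of motion by a homotopy, and transfer its growth rate to the
periodic layer by a trace inequality.
A second use of the maximum principle turns this into the lower bound.

Several algebraic ingredients are known, and we reprove them in the form we need.
The operators $J_{n,k}$ of Section \ref{s:dimer}, their exchange relation and their quadratic
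functional equation are due to Sergeev \cite{S99,S00,S03}; see \cite{S05} for the two-state case
and \cite{GK13} for general dimer models.
Sergeev also observed that their generating function annihilates a modified transfer matrix
\cite[App.~E]{S05}.
The scalar identity for open boundaries is of the kind that underlies free parafermions \cite{B89}.
At odd roots of unity it has been proved for a large class of diagrams in \cite{IKTY26}.
What is new here is the two-sided estimate \eqref{intro} and the analysis in
Sections \ref{s:bulk}, \ref{s:ext} and \ref{s:main} that leads to it.

The paper is arranged in the following way.
Section \ref{s:model} recalls the model.
Section \ref{s:bulk} establishes the bulk limit and the upper bound.
Section \ref{s:dimer} relates $Q(z)$ to quantum dimers, and Section \ref{s:ext} constructs the
extremal eigenvector.
The main theorem is proved in Section \ref{s:main}, and Section \ref{s:con} lists what remains open.
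Appendix \ref{app:k} compares two expressions for $\kappa$, and Appendix \ref{app:w} compares two
sign conventions for the weights.

\section{Zamolodchikov model}\label{s:model}

\subsection{Boltzmann weights}\label{ss:w}

Let $\theta=(\theta_1,\theta_2,\theta_3)$ be the angles of a spherical triangle with opposite sides
$a_1,a_2,a_3$, all lying in $(0,\pi)$. Set
\begin{equation}\label{cz}
c=\cot\frac{\theta_1}2,\qquad z=\e^{\ri a_3}\tan\frac{\theta_1}2\tan\frac{\theta_2}2 .
\end{equation}
We keep $c>0$ fixed and let $z$ vary in the upper half-plane $\HH$.
Using principal branches, define
\[
u=\sqrt z,\qquad A=\frac14\log\frac{1+u}{1-u},\qquad B=\frac14\log\frac{1-\ri cu}{1+\ri cu}.
\]
Thus $\tanh 2A=u$ and $\tanh 2B=-\ri cu$. For $z\in\HH$ we have
\begin{equation}\label{range}
\re A>0,\qquad 0<\im A<\tfrac\pi4,\qquad \re B>0,\qquad -\tfrac\pi4<\im B<0 .
\end{equation}

A layer is the torus $\Lambda=\Z_L\times\Z_M$, where $L,M\ge4$.
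The site $(i,j)$ lies in row $i$ and column $j$.
The plaquette labelled by $v\in\Lambda$ has corners $v+\delta_\alpha$, where
\[
\delta_0=(0,0),\qquad\delta_1=(1,0),\qquad\delta_2=(0,1),\qquad\delta_3=(1,1).
\]
A cube carries spins $s_0,\dots,s_3=\pm1$ at the corners of its top face and $s'_0,\dots,s'_3$ at the
corresponding corners of its bottom face.
Let $\gamma(x,\sigma)=-1$ if $x=\sigma=-1$, and $\gamma(x,\sigma)=1$ otherwise.
The weight of the cube is
\begin{equation}\label{W}
W(s|s')=\sum_{\sigma=\pm1}\gamma(s_0s_2s_1's_3',\sigma)
\exp\bigl(\sigma(As_0s_1+Bs_2s_3+\bar Bs_0's_1'+\bar As_2's_3')\bigr).
\end{equation}
This is the case $N=2$ of \cite[eqs.~(1.12), (2.13), (2.14), (2.17)]{BB93}, without the scalar
normalization factor. In the customary notation
$W(\mathsf{a}|\mathsf{efg}|\mathsf{bcd}|\mathsf{h})$ we have
$s=(\mathsf a,\mathsf g,\mathsf f,\mathsf b)$ and $s'=(\mathsf e,\mathsf c,\mathsf d,\mathsf h)$.
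The transfer matrix $T(\theta)=T_{L,M}(\theta)$ has entries
$T(\theta)_{s',s}=\prod_{v\in\Lambda}W(s|_v\,|\,s'|_v)$, where $s,s'\in\{\pm1\}^\Lambda$ and $s|_v$ lists
the four spins around $v$.
We quote its basic property.

\begin{theorem}[{\cite{BB92}, \cite[eq.~(3.4)]{BB93}}]\label{th:comm}
Transfer matrices with the same $\theta_1$ commute:
$[T(\theta_1,\theta_2,\theta_3),T(\theta_1,\theta_2',\theta_3')]=0$.
\end{theorem}

It will be used only to identify the spectral radius of $T(\theta)$ with its operator norm.

\subsection{Factorization}

For $s\in\{\pm1\}^4$ set
\[
\chi(A,B;s)=\begin{pmatrix}\e^{x}\\ s_0s_2\,\e^{-x}\end{pmatrix}\in\C^2,\qquad x=As_0s_1+Bs_2s_3 .
\]
Its component labelled by $\sigma=\pm1$ is $\gamma(s_0s_2,\sigma)\e^{\sigma x}$.
Let $Q(A,B)$ be the matrix whose columns are the product vectors
$\bigotimes_v\chi(A,B;s|_v)\in(\C^2)^{\otimes\Lambda}$, indexed by $s\in\{\pm1\}^\Lambda$.
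We write $\chi(z;s)=\chi(A,B;s)$ and
\[
Q(z)=Q(A,B),\qquad \widetilde Q(z)=Q(A,-B)^{\mathrm t},\qquad T(z,z')=Q(z')^\dagger Q(z).
\]
The following is a form of the factorization found in \cite{B86}.

\begin{lemma}\label{le:fac}
Let $z$ be given by \eqref{cz}, and put $z^*=-1/(c^2z)\in\HH$. Then $T(\theta)=T(z,z^*)$.
The matrix $T(\theta)$ is normal, and it is positive semidefinite if $\theta_2=\theta_3=\pi/2$.
\end{lemma}

\begin{proof}
Since $\sqrt{z^*}=\ri/(cu)$, the couplings of $z^*$ are $A^*=B+\ri\pi/4$ and $B^*=A-\ri\pi/4$.
The function $\gamma$ is multiplicative in $x$, and
$\gamma(x,\sigma)=\exp(\pm\ri\pi(1-x)(1-\sigma)/4)$ for either sign. Hence
\[
\gamma(s_1's_3',\sigma)\,\e^{\sigma(Bs_0's_1'+As_2's_3')}
=\e^{\ri\pi(s_2's_3'-s_0's_1')/4}\,\gamma(s_0's_2',\sigma)\,\e^{\sigma(A^*s_0's_1'+B^*s_2's_3')}.
\]
With the inner product antilinear in the first argument, this gives
\begin{equation}\label{phase}
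W(s|s')=\e^{\ri\pi(s_0's_1'-s_2's_3')/4}\,\langle\chi(z^*;s'),\chi(z;s)\rangle .
\end{equation}
The phases cancel in the product over $\Lambda$, so $T(\theta)=T(z,z^*)$.

The triangle with angles $(\theta_1,\pi-\theta_2,\pi-\theta_3)$ has sides $(a_1,\pi-a_2,\pi-a_3)$,
and \eqref{cz} assigns the point $z^*$ to it.
Therefore $T(\theta)^\dagger=T(z^*,z)=T(\theta_1,\pi-\theta_2,\pi-\theta_3)$, and normality follows from
Theorem \ref{th:comm}.
If $\theta_2=\theta_3=\pi/2$, then $z=z^*=\ri/c$.
\end{proof}

\subsection{Baxter's function}

For $|\re\zeta|<\pi/2$ let
\[
F(\zeta)=\frac1{2\pi}\int_0^\zeta\bigl(\log(2\cos t)+t\tan t\bigr)dt .
\]
For $z\in\HH$ define
\begin{equation}\label{h}
h(z)=\tfrac12\log2+\re F(\zeta_1)+\re F(\zeta_2),\qquad
\zeta_1=\tfrac\pi2+\ri\log u,\qquad \zeta_2=-\ri\log(cu).
\end{equation}
Baxter's formula, as reproduced in \cite[eqs.~(1.14)--(1.16)]{BM01}, reads
\begin{equation}\label{bax}
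\log\kappa=2h(z),
\end{equation}
with $z$ given by \eqref{cz}.
We take \eqref{bax} as the definition of $\kappa$. Its equivalence with \eqref{kap} is shown in
Appendix \ref{app:k}.
For real $x\ne0$, let $\omega(x)=\min(t,1/t)$, where $t=x$ if $x>0$ and $t=-c^2x$ if $x<0$.

\begin{lemma}\label{le:h}
The function $h$ is harmonic in $\HH$, and $h(z^*)=h(z)$.
It extends continuously to the real axis, apart from logarithmic singularities at $1$ and $-c^{-2}$,
and it is bounded near $\infty$. Its boundary values are
\begin{equation}\label{hb}
2h(x)=\log2-\tfrac12\log(1-\omega(x)).
\end{equation}
\end{lemma}

\begin{proof}
Both $\zeta_1$ and $\zeta_2$ map $\HH$ onto the strip $0<\re\zeta<\pi/2$, and $z\mapsto z^*$ exchanges them.
In the closed strip, $F'$ decays exponentially at both ends, and $F$ has a logarithmic singularity at
$\pi/2$.
On the imaginary axis $\re F=0$, so $\re F$ tends to $0$ at both ends.
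On the other boundary line we have $\frac{d}{dy}\re F(\frac\pi2+\ri y)=\frac14(\sgn y-\coth y)$.
Thus $\re F(\frac\pi2+\ri y)=-\frac14\log(1-\e^{-2|y|})$, which gives \eqref{hb}.
\end{proof}

\subsection{Subharmonic functions}

We recall two standard facts; see \cite[Sec.~2.3]{R95} and \cite[Thm.~4.1.9]{H90}.

\begin{itemize}
\item[(P1)]
Let $\psi$ be subharmonic in a sector of opening at most $\pi$.
Suppose that $\limsup\psi\le0$ at all but finitely many boundary points, and that $\psi$ grows at most
logarithmically at the remaining ones and at $\infty$. Then $\psi\le0$.
\item[(P2)]
Let $\psi_n$ be subharmonic in a domain and locally uniformly bounded above.
Then either $\psi_n\to-\infty$ locally uniformly, or a subsequence converges in $L^1_{\rm loc}$ to a
subharmonic function $\psi$. Along such a subsequence, $\limsup\psi_n\le\psi$ at every point.
\end{itemize}
Combining (P2) with the maximum principle gives a third fact.
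\begin{itemize}
\item[(P3)]
Let $g$ be harmonic and $\psi_n$ subharmonic in a domain, with $\psi_n\le g+o(1)$ locally uniformly.
If $\psi_n(z_0)\to g(z_0)$ at one point, then $\psi_n\to g$ in $L^1_{\rm loc}$.
\end{itemize}

\section{Bulk limit and upper bound}\label{s:bulk}

\subsection{Gluing}

The entries of $T(z,z')$ are products of the local weights
\[
W_{z,z'}(s|s')=\langle\chi(z';s'),\chi(z;s)\rangle=\e^y+s_0s_2s_0's_2'\,\e^{-y},
\qquad y=As_0s_1+Bs_2s_3+\overline{A'}s_0's_1'+\overline{B'}s_2's_3',
\]
where $A',B'$ are the couplings of $z'$.
Some of these weights may vanish, as they do at the isotropic point.
The next lemma lets us avoid them.

\begin{lemma}\label{le:nz}
Let $z,z'\in\HH$.
\begin{itemize}
\item[(a)] $W_{z,z'}(s|s)\neq0$ for every $s$.
\item[(b)] If two configurations differ by reversing both $s_\alpha$ and $s'_\alpha$ for one $\alpha$,
then their weights do not both vanish.
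\end{itemize}
\end{lemma}

\begin{proof}
In (a) the weight is $2\cosh y$, and $|\im y|<\pi/2$ by \eqref{range}.
In (b) the sign $s_0s_2s_0's_2'$ is unchanged, while $y$ changes by $\pm2(A\pm\overline{A'})$ or
$\pm2(B\pm\overline{B'})$.
If both weights vanished, this change would lie in $\ri\pi\Z$.
But \eqref{range} gives $\re(A+\overline{A'})>0$ and $0<|\im(A-\overline{A'})|<\pi/2$, and the same
holds for $B$.
\end{proof}

\begin{proposition}\label{pr:glue}
There are continuous functions $f$ and $C$ on $\HH\times\HH$ such that
\begin{equation}\label{glue}
\bigl|\log\|T_{L,M}(z,z')\|-LMf(z,z')\bigr|\le C(z,z')(L+M)\qquad(L,M\ge4).
\end{equation}
The function $f$ is subharmonic in $z$.
\end{proposition}

\begin{proof}
All constants in this proof are locally uniform in $(z,z')$.
A \emph{block} is an $L\times M$ rectangle of sites.
It consists of an outer ring and an $(L-2)\times(M-2)$ \emph{core}.
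Fix the top and bottom spins on the boundary of the core.
The product of $W_{z,z'}$ over the plaquettes of the core is then a matrix in the interior spins.
Let $N_{L,M}$ be the maximum of its norm over the fixed spins.

Tile the $pL\times p'M$ torus with $pp'$ blocks.
Fix the top and bottom spins at all sites that are not interior to a core; there are at most
$4pp'(L+M)$ such sites.
The corresponding submatrix of $T_{pL,p'M}$ is a tensor product of core matrices, multiplied by a scalar.
The scalar is the product of the weights of at most $3pp'(L+M)$ remaining plaquettes.
Summing over the fixed spins gives the upper bound in
\begin{equation}\label{tile}
\bigl|\log\|T_{pL,p'M}\|-pp'\log N_{L,M}\bigr|\le C\,pp'(L+M).
\end{equation}

For the lower bound, choose maximizing spins on the boundary of each core.
Then fill each ring one site at a time, always taking equal top and bottom spins.
Fill two opposite sides first, without their corners, and then the other two sides.
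Each new site completes at most one plaquette of the block.
By Lemma \ref{le:nz}(b), its spin can be chosen so that this weight is bounded away from zero.
A plaquette that is not contained in a block has all its corners on rings, so its weight is nonzero by
Lemma \ref{le:nz}(a). This proves \eqref{tile}.

Put $f_{L,M}=(LM)^{-1}\log\|T_{L,M}\|$.
It is finite by Lemma \ref{le:nz}(a), continuous, and subharmonic in $z$.
By \eqref{tile}, $|f_{pL,p'M}-f_{L,M}|\le2C(L^{-1}+M^{-1})$.
Comparing both $f_{L,M}$ and $f_{L',M'}$ with $f_{LL',MM'}$ shows that $f_{L,M}$ converges locally
uniformly, at the rate stated in \eqref{glue}.
\end{proof}

\subsection{Upper bound}

\begin{proposition}\label{pr:up}
For $z\in\HH$, both $\log\|Q(z)\|$ and $\log\|\widetilde Q(z)\|$ are at most $LMh(z)+\frac12(L+M)$.
In particular, $f(z,z')\le h(z)+h(z')$.
\end{proposition}

\begin{proof}
Both functions are subharmonic and grow at most logarithmically at $1$, $-c^{-2}$ and $\infty$.
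By (P1) it suffices to prove the bound at real points $x\ne0,1,-c^{-2}$.
There are four cases:
\[
\begin{array}{c|cccc}
 & 0<x<1 & x>1 & -c^{-2}<x<0 & x<-c^{-2}\\ \hline
A\in & \R & \R+\ri\pi/4 & \ri\R & \ri\R\\
B\in & \ri\R & \ri\R & \R & \R-\ri\pi/4\\
\alpha & 0 & 1 & 2 & 3
\end{array}
\]
In each case, for every $s$ and both signs,
\[
\|\chi(A,\pm B;s)\|^2=2\cosh(2\re A+2\re B)=2(1-\omega(x))^{-1/2}=\e^{2h(x)}.
\]
Moreover, reversing the single spin $s_\alpha$ indicated in the table produces an orthogonal vector.
Indeed, the inner product equals $1-1$ for $\alpha=0,2$, and $2\cosh(\ri\pi/2)$ for $\alpha=1,3$.

Consider two distinct configurations on $\Lambda$ that agree on row $0$ and column $0$.
Among the sites of $\{1,\dots,L-1\}\times\{1,\dots,M-1\}$ where they differ, take one that is extreme in
the diagonal direction pointing away from corner $\alpha$ across a plaquette.
The plaquette having this site as its corner $\alpha$ has no other differing corner.
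So the two columns of $Q(A,\pm B)$ are orthogonal.
The columns therefore split into $2^{L+M-1}$ orthogonal families, and each column has norm $\e^{LMh(x)}$.
Hence $\|Q(A,\pm B)\|\le2^{(L+M)/2}\e^{LMh(x)}$.
\end{proof}

\section{Quantum dimers}\label{s:dimer}

\subsection{Dimer configurations and Pauli strings}

A \emph{dimer configuration} $D$ assigns a type $\alpha_v\in\{0,1,2,3\}$ to each $v\in\Lambda$ so that
$v\mapsto v+\delta_{\alpha_v}$ is a permutation of $\Lambda$.
Equivalently, it matches each plaquette with one of its corners.
The nontrivial cycles of the permutation are disjoint simple closed curves on the torus.
All steps are nonnegative, so these curves have one and the same primitive homology class.
Define the class $[D]=(n,k)$ by $\sum_v\delta_{\alpha_v}=(Ln,Mk)$. Then $0\le n\le M$ and $0\le k\le L$,
and there are $\gcd(n,k)$ nontrivial cycles. Consequently
\begin{equation}\label{eps}
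\ve(D):=\sgn(D)\,(-1)^{\#\{v:\,\alpha_v\ne0\}}=(-1)^{\gcd(n,k)}=(-1)^{n+k+nk}=:\ve(n,k).
\end{equation}
For each column $j$, let $I_j(D)$ be the set of $i\in\Z_L$ such that $(i,j)$ is the endpoint of a step of
type $2$ or $3$. It has $k$ elements.

Let $\sX,\sY,\sZ$ be the Pauli matrices, and put $(\sP^0,\sP^1,\sP^2,\sP^3)=(1,\sZ,\sX,\sY)$.
Given positive weights $w_{v,\alpha}$, define
\[
w(D)=\prod_vw_{v,\alpha_v},\qquad \sP_D=\bigotimes_v\sP^{\alpha_v},\qquad
J_{n,k}=\sum_{[D]=(n,k)}w(D)\sP_D .
\]
The \emph{standard weights} are $w_{v,3}=c$ and $w_{v,\alpha}=1$ for $\alpha\ne3$.
They are understood unless stated otherwise.
For $I\subset\Z_L$ we also set
\[
J^I(\lambda)=\sum_{I_0(D)=I}\lambda^{n}w(D)\sP_D,\qquad
\cZ^I(r)=\sum_{I_0(D)=I}r^{n}w(D)^2,
\]
where $n$ is the first component of $[D]$. Let $\ell_k$ denote the line $\ri^{k+1}\R$.

\begin{proposition}\label{pr:J}
For arbitrary positive weights the following hold.
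\begin{itemize}
\item[(a)] $J_{n,k}J_{n',k'}=(-1)^{nk'+n'k}J_{n',k'}J_{n,k}$.
\item[(b)] If $|I|=k$ and $\lambda\in\ell_k$, then
$J^I(\lambda)^\dagger J^I(\lambda)=\cZ^I(|\lambda|^2)\cdot1$.
\end{itemize}
\end{proposition}

\begin{proof}
Superimpose two matchings $D,D'$.
The edges on which they differ form disjoint simple loops.
Exchanging $D$ and $D'$ along one loop gives a new pair with the same loops and the same product
$w(D)w(D')$. We claim that
\begin{equation}\label{flip}
\text{this exchange reverses the sign of }\ \ve(D)\sP_D\sP_{D'} .
\end{equation}
Suppose the loop passes through $m$ plaquettes, and one of the two types is $0$ at exactly $m_0$ of them.
Then $\sP_D\sP_{D'}$ is multiplied by $(-1)^{m-m_0}$.
By \eqref{eps}, $\ve(D)$ is multiplied by $(-1)^{m-1}(-1)^{m_0}$.
This proves \eqref{flip}.

(a) An exchange along a null-homologous loop preserves $[D]$ and $[D']$.
We order the plaquettes and always use the first such loop.
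By \eqref{flip}, all pairs having a null-homologous loop cancel in $J_{n,k}J_{n',k'}$, and likewise in the
opposite product.
For a remaining pair, the $p$ loops have classes $\pm\xi$ with $\xi$ primitive.
Hence $(-1)^p=\ve(n'-n,k'-k)$.
Exchanging along all the loops and using \eqref{flip}, we get
\[
\sP_{D'}\sP_D=\ve(n,k)\,\ve(n',k')\,\ve(n'-n,k'-k)\,\sP_D\sP_{D'}=(-1)^{nk'+n'k}\sP_D\sP_{D'} .
\]

(b) On $\ell_k$ we have $\bar\lambda^n=(-1)^k\ve(n,k)\lambda^n$. Thus
\[
J^I(\lambda)^\dagger J^I(\lambda)=(-1)^k\sum_{I_0(D)=I_0(D')=I}
\lambda^{n+n'}w(D)w(D')\,\ve(D)\sP_D\sP_{D'} .
\]
An exchange along any loop preserves $n+n'$ and the condition $I_0(D)=I_0(D')=I$.
By \eqref{flip} only the terms with $D=D'$ survive, and they sum to $\cZ^I(|\lambda|^2)$.
\end{proof}

\begin{remark}
Rotating two dimers around an elementary face multiplies $\sP_D$, up to a phase, by $\sX\otimes\sX$ or
$\sZ\otimes\sZ$ on two neighbouring plaquettes.
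These operators obey the relations of the Y-variables of the square quiver in \cite{IKT24} at $q^2=-1$.
\end{remark}

\subsection{Commuting operators}

Put $U=\prod_i\sZ_{(i,0)}$ and $V=\prod_j\sX_{(0,j)}$.
Counting types along column $0$ and row $0$ gives, for $[D]=(n,k)$,
\begin{equation}\label{UV}
UV=-VU,\qquad U\sP_D=(-1)^k\sP_DU,\qquad V\sP_D=(-1)^n\sP_DV .
\end{equation}
By Proposition \ref{pr:J}(a), the operators $\ri^{nk}J_{n,k}V^k$ are Hermitian, and they commute with one
another and with $U$. We form the generating functions
\begin{gather*}
\st_k(\lambda)=\sum_nJ_{n,k}V^k\lambda^n=\sum_{|I|=k}J^I(\lambda)V^k,\\
\cJ(\lambda,\mu)=\sum_{n,k}J_{n,k}\lambda^n\mu^k=\sum_k\st_k(\lambda)V^k\mu^k,\qquad
\cJ^\vee(\lambda,\mu)=\sum_{n,k}\ve(n,k)J_{n,k}\lambda^n\mu^k .
\end{gather*}
The operators $\st_k(\lambda)$ form a commuting normal family, and $\st_k(\ri^k)$ is Hermitian.
From \eqref{UV} we also obtain
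\begin{equation}\label{conj}
2\cJ=U\cJ^\vee U+V\cJ^\vee V+UV\cJ^\vee VU-\cJ^\vee .
\end{equation}

\subsection{Relation to $Q(z)$}

Let $\nu=\nu(z)=\cosh2B/\cosh2A$.
It is holomorphic and nonzero in $\HH$, and
\[
\nu(z)^2=\frac{1-z}{1+c^2z}.
\]
At fixed $|z|$, the modulus $|\nu(z)|$ is a strictly increasing function of $|\arg z|\in[0,\pi]$.

\begin{proposition}\label{pr:QQ}
For $z\in\HH$,
\[
Q(z)\widetilde Q(z)=(2\cosh2A)^{LM}\cJ(u^L,\nu^M),\qquad
\widetilde Q(z)\,\cJ^\vee(u^L,\nu^M)=0 .
\]
\end{proposition}

\begin{proof}
Set $\sK_\pm(s)=\cosh2A\,\bigl(s_0\pm(s_1u\sZ+s_2\nu\sX+s_3cu\nu\sY)\bigr)$. Then
\[
\sK_+(s)=\begin{pmatrix}s_0\e^{2As_0s_1}&s_2\e^{2Bs_2s_3}\\ s_2\e^{-2Bs_2s_3}&s_0\e^{-2As_0s_1}\end{pmatrix}
=s_0\,\chi(A,B;s)\,\chi(A,-B;s)^{\mathrm t}.
\]
Hence $Q\widetilde Q=\sum_s\prod_vs(v)\bigotimes_v\sK_+(s|_v)$.
Expand the tensor product by choosing one corner of each plaquette.
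A term survives the sum over $s$ only if every site is chosen an odd number of times, and so exactly once.
This gives the first identity.

The matrix $\sK_-(s)$ is the adjugate of the rank one matrix $\sK_+(s)$, so
\begin{equation}\label{ker}
\chi(A,-B;s)^{\mathrm t}\,\sK_-(s)=0 .
\end{equation}
Let $\mathcal K$ be the $\Lambda\times\Lambda$ matrix whose row $v$ has the entries
$1,\,-u\sZ_v,\,-\nu\sX_v,\,-cu\nu\sY_v$ in the columns $v+\delta_0,\dots,v+\delta_3$.
Entries from different rows commute, and $\det\mathcal K=\cJ^\vee(u^L,\nu^M)$ by \eqref{eps}.
Applying row $s$ of $\widetilde Q$ to it gives the determinant of the matrix with entries
$\chi(A,-B;s|_v)^{\mathrm t}\mathcal K_{v,v'}$.
We regard these entries as linear forms in commuting variables, two variables for each $v$.
By \eqref{ker}, the columns of this matrix satisfy a linear relation with coefficients $s(v')$.
So the determinant vanishes.
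\end{proof}

\section{An extremal eigenvector}\label{s:ext}

In this section $L$ is fixed and $M$ tends to infinity.

\subsection{A bound for all eigenvalues}

Let $0\le k\le L$ and $r\ge0$.
Let $z_1,\dots,z_L$ be the $L$-th roots of $(-1)^{k+1}r$, ordered by nondecreasing $|\arg z_j|$. Define
\begin{equation}\label{rho}
\rho_k(r)=\prod_{j\le k}|1+c^2z_j|\prod_{j>k}|1-z_j| .
\end{equation}
For $r>0$ we have $|\arg z_k|=\pi(k-1)/L$ if $k\geq 1$, and $|\arg z_{k+1}|=\pi(k+1)/L$ if $k<L$.
It follows that $\rho_k$ is positive and continuous on $[0,\infty)$, and
$\log\rho_k(r)=\log(1+r)+O(1)$.

\begin{lemma}\label{le:cl}
We have $\sum_{|I|=k}\cZ^I(r)\le2^L\rho_k(r)^M$.
If $1\le|I|=k\le L-1$ and $r>0$, then $\cZ^I(r)^{1/M}\to\rho_k(r)$.
\end{lemma}

\begin{proof}
Let $S_1,S_2$ be the two commuting shifts on $\C^\Lambda$, twisted so that $S_1^L=x$ and $S_2^M=y$.
By \eqref{eps},
\[
\sum_D\ve(D)w(D)^2x^ny^k=\det(1-S_1-S_2-c^2S_1S_2)
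=\prod_{\xi^L=x}\bigl((1-\xi)^M-y(1+c^2\xi)^M\bigr).
\]
Take $x=(-1)^{k+1}r$ and compare the coefficients of $y^k$. This gives
\begin{equation}\label{sumS}
\sum_{|I|=k}\cZ^I(r)=\sum_{S\subset\{1,\dots,L\},\ |S|=k}\
\prod_{j\in S}(1+c^2z_j)^M\prod_{j\notin S}(1-z_j)^M .
\end{equation}
By the monotonicity of $|\nu|$, the term with $S=\{1,\dots,k\}$ has the largest modulus, namely
$\rho_k(r)^M$. For $r>0$ it is the only such term. This proves the inequality.

A dimer configuration can be built column by column, with the sets $I_j$ as states.
Thus $\cZ^I(r)=(\mathsf g^M)_{I,I}$ for a nonnegative matrix $\mathsf g$ indexed by $k$-subsets.
In one step a subset may stay fixed, or one element $i$ may move to a vacant position $i+1$.
So $\mathsf g$ is primitive.
By \eqref{sumS} its Perron eigenvalue is $\rho_k(r)$, and the limit follows.
\end{proof}

On each of the two half-planes bounded by $\ell_k$, let $\varphi_k(\lambda)$ be the Poisson integral of the
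boundary function $\frac12\log\rho_k(|\lambda|^2)$.
Then $\varphi_k$ is continuous on $\C$ and harmonic off $\ell_k$, and
$\varphi_k(\lambda)=\log(1+|\lambda|)+O(1)$.
Proposition \ref{pr:J}(b) and Lemma \ref{le:cl} give
$\|\st_k(\lambda)\|\le2^L\rho_k(|\lambda|^2)^{M/2}$ on $\ell_k$. By (P1),
\begin{equation}\label{tup}
\|\st_k(\lambda)\|\le2^L\e^{M\varphi_k(\lambda)}\qquad(\lambda\in\C,\ 0\le k\le L).
\end{equation}
We will show that a single eigenvector attains this bound, to exponential order, at $\lambda=\ri^k$ for all
$1\le k\le L-1$.

\subsection{The open layer}

For $1\le k\le L-1$, let $I^{(k)}=\{0,1,\dots,k-1\}$ and
\[
\st_k^{\rm op}(\lambda)=J^{I^{(k)}}(\lambda)V^k,\qquad
\Pi_k=\{\lambda\in\C:\re(\ri^{-k}\lambda)\ge0\}.
\]
The boundary of $\Pi_k$ is $\ell_k$.

\begin{proposition}\label{pr:open}
The operators $\st_k^{\rm op}(\lambda)$ form a commuting normal family.
They have a joint eigenvector whose eigenvalue $t_k^{\rm op}(\lambda)$ has no zero in $\Pi_k$, for every
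$k=1,\dots,L-1$.
\end{proposition}

\begin{proof}
Introduce parameters $\eta_j>0$.
Multiply the weight of each step of type $2$ or $3$ ending at $(i,j)$ by $\eta_j^{\,i}$, where $0\le i<L$.
Divide the resulting $\st_k$ by $\prod_j\eta_j^{k(k-1)/2}$, let $\eta_0\to0$, and set the other $\eta_j$
equal to $\eta\in[0,1]$. We obtain
\[
\st_k^\eta(\lambda)=\sum_{I_0(D)=I^{(k)}}\lambda^nw(D)\prod_{j\ne0}\eta^{\,e(I_j(D))}\,\sP_DV^k,
\qquad e(I)=\sum_{i\in I}i-\frac{k(k-1)}2 .
\]
Here $e(I)\ge0$, with equality only for $I=I^{(k)}$.
By Proposition \ref{pr:J}(a) and continuity, these operators form a commuting normal family for each
$\eta$. At $\eta=1$ they equal $\st_k^{\rm op}$.

There is exactly one $D$ in the sum with $n=0$, and exactly one with $n=M$.
Both have $I_j=I^{(k)}$ for all $j$, and their weights are $1$ and $c^{kM}$.
Hence every eigenvalue of $\st_k^\eta(\lambda)$ is a polynomial of degree $M$ whose leading coefficient has
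modulus $c^{kM}$.
By Proposition \ref{pr:J}(b), it has modulus at least $1$ on $\ell_k$.
So its zeros can neither cross $\ell_k$ nor escape to infinity as $\eta$ varies.
The joint spectrum of commuting normal matrices depends continuously on the matrices.
Therefore the set of $\eta$ for which the required eigenvector exists is open and closed in $[0,1]$.
It remains to treat $\eta=0$.

At $\eta=0$ we have $I_j=I^{(k)}$ for all $j$.
The plaquettes of column $j$ must then be matched with the sites $(i,j+1)$ for $i\in I^{(k)}$ and $(i,j)$
for $i\notin I^{(k)}$. There is one such site in each row.
So either all steps in the column stay in their rows, or all move up by one row.
Suppressing the index $j$, the column contributes
\[
\prod_{i=0}^{k-1}\sX_i+c^k\lambda\,\sY_{L-1}\prod_{i=0}^{k-2}\sY_i\prod_{i=k-1}^{L-2}\sZ_i
=\prod_{i=0}^{k-1}\sX_i\cdot\bigl(1-\ri^kc^k\lambda\,\Gamma_k\bigr),
\qquad
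\Gamma_k=\sY_{k-1}\sY_{L-1}\prod_{i\ne k-1,\,L-1}\sZ_i .
\]
Write $\Gamma_{k,j}$ for $\Gamma_k$ acting on column $j$.
A product of $\sX$ along a full row anticommutes with every $\Gamma_{k,j}$. Hence
\[
\st_k^0(\lambda)=C_k\prod_j\bigl(1-\ri^{-k}c^k\lambda\,\Gamma_{k,j}\bigr),\qquad
C_k=\Bigl(\prod_{i<k}\prod_j\sX_{(i,j)}\Bigr)V^k .
\]
Each $C_k$ is a product of $2k$ such row operators.
So the $C_k$ commute with one another and with all $\Gamma_{l,j}$.
The $\Gamma_{k,j}$ are commuting Hermitian Pauli strings.
No nonempty product of them is a scalar, because $\Gamma_{k,j}$ is the only one that is off-diagonal at
the position $(k-1,j)$.
Thus the subspace on which all $\Gamma_{k,j}=-1$ is nonzero.
It contains a joint eigenvector of the $C_k$, and for this vector the eigenvalues are
$\pm(1+c^k\ri^{-k}\lambda)^M$. These have no zero in $\Pi_k$.
\end{proof}

\subsection{The periodic layer}

\begin{proposition}\label{pr:ext}
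There are a sequence $M\to\infty$ and unit joint eigenvectors $\Phi=\Phi_M$ of $U$ and all
$\st_k(\lambda)$, with eigenvalues $t_k(\lambda)$, such that
\[
\frac1M\log|t_k(\ri^k)|\longrightarrow\varphi_k(\ri^k)\qquad(1\le k\le L-1).
\]
\end{proposition}

\begin{proof}
Consider the Hermitian operators and the number
\[
O=\prod_{k=1}^{L-1}\st_k(\ri^k),\qquad O^{\rm op}=\prod_{k=1}^{L-1}\st_k^{\rm op}(\ri^k),\qquad
\varphi=\sum_{k=1}^{L-1}\varphi_k(\ri^k).
\]
Take the eigenvector from Proposition \ref{pr:open}.
Since $t_k^{\rm op}$ has no zero in $\Pi_k$, the value $\log|t_k^{\rm op}(\ri^k)|$ is the Poisson integral
of $\log|t_k^{\rm op}|$ over $\ell_k$.
On that line, $\log|t_k^{\rm op}(\lambda)|=\frac12\log\cZ^{I^{(k)}}(|\lambda|^2)\ge0$.
Lemma \ref{le:cl} and Fatou's lemma give
\begin{equation}\label{opl}
\liminf_{M\to\infty}\|O^{\rm op}\|^{1/M}\ge\e^{\varphi}.
\end{equation}

The exponent $n$ counts the steps from row $L-1$ to row $0$, and $V$ is a product over columns.
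So we can write
\[
\st_k(\ri^k)=\sum_{I_0,\dots,I_{M-1}}\ \bigotimes_{j\in\Z_M}\mathsf l_k(I_j,I_{j+1}),
\]
where $\mathsf l_k(I,I')$ acts on one column and does not depend on $j$ or $M$.
Fixing $I_0=I^{(k)}$ in this sum gives $\st_k^{\rm op}(\ri^k)$.
Fix an integer $K\ge1$ and take traces column by column.
We obtain a finite matrix $\Theta$, independent of $M$ and indexed by $2K(L-1)$-tuples of subsets, and an
index $\mathbf I$ such that
\[
\Tr O^{2K}=\Tr\Theta^M,\qquad \Tr\,(O^{\rm op})^{2K}=(\Theta^M)_{\mathbf I,\mathbf I}.
\]
Since $\|O^{\rm op}\|^{2K}\le\Tr(O^{\rm op})^{2K}$, the bound \eqref{opl} gives
$\spr\Theta\ge\e^{2K\varphi}$.
For any matrix, $\limsup_M|\Tr\Theta^M|^{1/M}=\spr\Theta$, as one sees from the poles of
$\sum_Mx^M\Tr\Theta^M$.
Finally, $\Tr O^{2K}\le2^{LM}\|O\|^{2K}$. Hence
\[
\limsup_{M\to\infty}\|O\|^{1/M}\ge2^{-L/(2K)}\e^{\varphi}.
\]
Let $K\to\infty$, and choose $\Phi$ with $\prod_k|t_k(\ri^k)|=\|O\|$.
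Along a subsequence the product attains the exponential rate $\varphi$.
By \eqref{tup}, each factor must then attain its own rate $\varphi_k(\ri^k)$.
\end{proof}

\section{Partition function per site}\label{s:main}

\subsection{Dominant terms}

For fixed $L$, the open sectors
\[
\Sigma_k=\Bigl\{z:\ \Bigl|\arg z-\frac{\pi k}L\Bigr|<\frac\pi L\Bigr\}\qquad(1\le k\le L-1)
\]
cover $\HH$. The map $z\mapsto u^L$ sends $\Sigma_k$ onto the interior of $\Pi_k$, and sends
$\e^{\ri\pi k/L}$ to $\ri^k$. Define
\[
g_l(z)=\varphi_l(u^L)+l\log|\nu(z)|,\qquad
R(z)=\frac12\sum_{\xi^L=z^L}\log\max\bigl(|1-\xi|,\ |\nu(z)|^2|1+c^2\xi|\bigr).
\]
The function $g_l$ is harmonic in $\Sigma_k$ when $l\equiv k\bmod2$, and $R$ is subharmonic in $\HH$.
Both are continuous up to the real axis, apart from at most logarithmic singularities at $1$, $-c^{-2}$
and $\infty$.

\begin{lemma}\label{le:dom}
In $\Sigma_k$ we have $g_k\ge R$. We also have $g_k>g_l$ there whenever $0\le l\le L$, $l\ne k$ and
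$l\equiv k\bmod2$.
\end{lemma}

\begin{proof}
Let $z\in\partial\Sigma_k$ with $z\ne0,1,-c^{-2}$. Then $z^L=(-1)^{k+1}r$ with $r>0$.
So $z$ is one of the roots $z_j$ in \eqref{rho}, and for $l\equiv k\bmod2$,
\[
2g_l(z)=\sum_{j\le l}\log\bigl(|\nu(z)|^2|1+c^2z_j|\bigr)+\sum_{j>l}\log|1-z_j| .
\]
In the maximum defining $R$, the second entry is the larger one exactly when $|\arg z|>|\arg z_j|$, and
the two entries are equal when $|\arg z|=|\arg z_j|$.
On the lower boundary ray, $|\arg z_k|=\arg z<|\arg z_{k+1}|$.
On the upper boundary ray, $|\arg z_k|<\arg z=|\arg z_{k+1}|$.
Hence $g_k=R\ge g_l$ on both rays.
The inequality is strict on the lower ray if $l>k$, and on the upper ray if $l<k$.
Now apply (P1) and the strong maximum principle.
\end{proof}

\subsection{Lower bound}

\begin{proposition}\label{pr:low}
For all $z\in\HH$ we have $f(z,z)=2h(z)$.
\end{proposition}

\begin{proof}
By Proposition \ref{pr:up}, it suffices to prove $f(z,z)\ge2h(z)$.
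Fix $L\ge4$, and let $M\ge L$ run through the sequence of Proposition \ref{pr:ext}.
The vectors $\Phi$ and $V\Phi$ have opposite $U$-eigenvalues, so they are orthogonal.
Their span $E$ is invariant under $U$, $V$ and all $J_{n,k}$.
For $\beta=0,1$ define the holomorphic functions
\[
m_\beta(z)=\langle\Phi,\cJ(u^L,\nu^M)V^\beta\Phi\rangle
=\sum_{l\equiv\beta\bmod2}t_l(u^L)\,\nu^{Ml},\qquad
y_\beta(z)=\widetilde Q(z)V^\beta\Phi .
\]
Proposition \ref{pr:QQ} gives
\begin{equation}\label{my}
(2\cosh2A)^{LM}m_\beta(z)=\langle\Phi,Q(z)y_\beta(z)\rangle .
\end{equation}

\emph{Step 1: the size of $m_\beta$.}
Let $k\equiv\beta\bmod2$.
By \eqref{tup} and Lemma \ref{le:dom}, $|m_\beta|\le(L+1)2^L\e^{Mg_k}$ in $\Sigma_k$.
At $z=\e^{\ri\pi k/L}$, the term $l=k$ has modulus $\e^{M(g_k+o(1))}$ by Proposition \ref{pr:ext}, while
the other terms are exponentially smaller. By (P3),
\begin{equation}\label{mlim}
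\frac1M\log|m_\beta|\longrightarrow g_k\quad\text{in }L^1_{\rm loc}(\Sigma_k).
\end{equation}

\emph{Step 2: a rank one relation.}
We claim that $m_0y_1=m_1y_0$. This is trivial where $m_0=m_1=0$.
At any other point, $\cJ$ is nonzero on $E$, and so is $\cJ^\vee$ by \eqref{conj}.
By Proposition \ref{pr:QQ}, $\widetilde Q$ annihilates the nonzero subspace $\cJ^\vee E\subset E$.
So $y_0$ and $y_1$ are linearly dependent.
By \eqref{my}, $m_0$ and $m_1$ are their images under a single linear functional, and the claim follows.

\emph{Step 3: a superharmonic minorant.}
Put $b(z)=L\log|2\cosh2A|$ and $\psi_\beta^M=\frac1M\log\|y_\beta\|$.
By Step 2, the function
\[
\Psi^M=b+\frac1M\log|m_\beta|-\psi_\beta^M
\]
is independent of $\beta$ almost everywhere.
By \eqref{my} and \eqref{glue},
\begin{equation}\label{Psi}
\Psi^M(z)\le\frac1M\log\|Q(z)\|\le\frac L2f(z,z)+C(z,z).
\end{equation}
The functions $\psi^M_\beta$ are subharmonic, and $\psi_\beta^M\le Lh+1$ by Proposition \ref{pr:up}.
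They stay bounded below at $\e^{\ri\pi k/L}$ for $k\equiv\beta\bmod 2$, by \eqref{Psi} and Step 1.
By (P2), after passing to a subsequence they converge in $L^1_{\rm loc}(\HH)$ to subharmonic functions
$\psi_\beta\le Lh+1$.
By \eqref{mlim}, $\Psi^M$ converges in $L^1_{\rm loc}(\Sigma_k)$ to
\[
\Psi=b+g_k-\psi_\beta\qquad(\beta\equiv k\bmod2).
\]
This expression is superharmonic in $\Sigma_k$.
On overlapping sectors the expressions agree almost everywhere, and hence everywhere.
So $\Psi$ is superharmonic in all of $\HH$. Lemma \ref{le:dom} gives
\begin{equation}\label{Psil}
\Psi\ge b+R-Lh-1 .
\end{equation}

\emph{Step 4: boundary values.}
For real $x>0$, the first entry is maximal in every term of $R(x)$, so $R(x)=\frac12\log|1-x^L|$.
For $x<0$ the second entry is maximal, so $R(x)=L\log|\nu(x)|+\frac12\log|1-(-c^2x)^L|$.
Use $|\cosh2A|=|1-x|^{-1/2}$ together with \eqref{hb}. In both cases we find
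\[
b(x)+R(x)=2Lh(x)+\tfrac12\log\bigl(1-\omega(x)^L\bigr)
\ge2Lh(x)+\tfrac12\log\bigl(1-\omega(x)\bigr)\ge(2L-2)h(x).
\]
By \eqref{Psil}, the subharmonic function $(L-2)h-1-\Psi$ is at most $(2L-2)h-b-R$.
The latter is nonpositive on the real axis and has at most logarithmic singularities.
So (P1) gives $\Psi\ge(L-2)h-1$ in $\HH$.

Combining this with \eqref{Psi}, we obtain
\[
(L-2)h(z)-1\le\frac L2f(z,z)+C(z,z).
\]
This holds almost everywhere, and hence everywhere by continuity.
The functions $h$, $f$ and $C$ do not depend on $L$.
Dividing by $L$ and letting $L\to\infty$ completes the proof.
\end{proof}

\subsection{Baxter's formula}

We can now prove the main result.

\begin{theorem}\label{th:main}
For every spherical triangle $\theta$ there is a constant $C$ such that, for all $L,M\ge4$,
\[
\bigl|\log\spr T_{L,M}(\theta)-LM\log\kappa\bigr|\le C(L+M),
\]
where $\kappa$ is given by Baxter's formula \eqref{bax}, or equivalently by \eqref{kap}.
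Moreover, $\spr T_{L,M}(\theta)=\|T_{L,M}(\theta)\|$.
\end{theorem}

\begin{proof}
Fix $z'\in\HH$.
The function $z\mapsto f(z,z')-h(z)-h(z')$ is subharmonic by Proposition \ref{pr:glue} and nonpositive by
Proposition \ref{pr:up}. It vanishes at $z=z'$ by Proposition \ref{pr:low}.
By the maximum principle it vanishes identically.
In particular, $f(z,z^*)=h(z)+h(z^*)=2h(z)=\log\kappa$ by Lemma \ref{le:h}.
The theorem follows from \eqref{glue} and Lemma \ref{le:fac}.
\end{proof}

Let $Z_{L,M,K}=\Tr T_{L,M}(\theta)^K$ be the periodic partition function.
Let $Z^{\mathbf b}_{L,M,K}$ be the partition function of a box of $L\times M\times K$ cubes whose boundary
spins are fixed to a configuration $\mathbf b$.

\begin{corollary}\label{co:Z}
For $L,M\ge4$ and $K\ge1$ the following hold, with implied constants depending only on $\theta$.
\begin{itemize}
\item[(a)] For every $\theta$,
$\ \limsup_{K\to\infty}K^{-1}\log|Z_{L,M,K}|=LM\log\kappa+O(L+M)$.
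\item[(b)] If $\theta_2=\theta_3=\pi/2$, then $Z_{L,M,K}>0$ and
$\ \log Z_{L,M,K}=LMK\log\kappa+O(LM+MK+KL)$.
\item[(c)] For every $\theta$,
$\ \max_{\mathbf b}\log|Z^{\mathbf b}_{L,M,K}|=LMK\log\kappa+O(LM+MK+KL)$.
\end{itemize}
\end{corollary}

\begin{proof}
Part (a) follows from $\limsup_K|\Tr T^K|^{1/K}=\spr T$.
In part (b), $T$ is positive semidefinite, so $\|T\|^K\le Z_{L,M,K}\le2^{LM}\|T\|^K$.

For (c), note that on a rectangle the phases in \eqref{phase} multiply to a function of the boundary spins.
So $Z^{\mathbf b}$ is an entry of a product of $K$ matrices, each of norm at most $N_{L+3,M+3}$.
By \eqref{tile} and Theorem \ref{th:main}, this norm is at most $\kappa^{LM}\e^{O(L+M)}$.
Conversely, some entry of $T^K$ has modulus at least $2^{-LM}(\spr T)^K$.
Fixing the spins on row $0$ and column $0$ of each intermediate layer writes this entry as a sum of at most
$2^{K(L+M)}$ box partition functions.
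\end{proof}

At the isotropic point $\theta_j=a_j=\pi/2$, all $\beta_j$ equal $\pi/4$, and $\cL(\pi/4)=\mathrm G/2$.
So \eqref{kap} gives $\kappa=2^{3/4}\e^{2\mathrm G/\pi}$.
The normalization factor omitted in \eqref{W} equals $\sqrt2-1$ at this point
\cite[eqs.~(2.23), (2.24)]{BB93}.
Restoring it gives $2^{3/4}(\sqrt2-1)\e^{2\mathrm G/\pi}=1.2480\ldots$, the value announced in \cite{B84}.

\section{Conclusion}\label{s:con}

We have proved Baxter's formula for the Zamolodchikov model throughout the physical domain, with an error of
the order of the boundary.
The analyticity that Baxter had to assume appears here, in the bulk limit, as a consequence of the identity
$f(z,z')=h(z)+h(z')$.
The role of the quantum dimer Hamiltonians is to supply an eigenvector that attains the upper bound.

Two questions are left open.
First, for general angles the leading eigenvalues may carry phases.
We have not excluded cancellations in $\Tr T^K$ for particular $K$, which is why Corollary \ref{co:Z}(a)
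involves an upper limit.
Second, Bazhanov and Baxter \cite{BB93} found by Baxter's method that the suitably normalized $N$-state model
satisfies $\log\kappa_N=\frac{2(N-1)}N\log\kappa_2$.
Our argument uses the orthogonality in Proposition \ref{pr:up} and the Hermiticity of Pauli strings, and it
does not cover $N\ge3$.

\appendix

\section{Equivalence of \eqref{kap} and \eqref{bax}}\label{app:k}

Put $\phi(z)=4\re F(\zeta_1)$. Then $4\re F(\zeta_2)=\phi(-c^2\bar z)$, and so
\[
2h(z)=\log2+\tfrac12\phi(z)+\tfrac12\phi(-c^2\bar z).
\]
By the proof of Lemma \ref{le:h}, $\phi$ has the boundary values $-\log(1-\min(x,1/x))$ for $x>0$ and $0$
for $x<0$. Comparing boundary values and using (P1), we get
\[
\phi(z)=-\log|1-z|+\frac1\pi\im\bigl(\mathrm{Li}_2(z)-\mathrm{Li}_2(1-z)\bigr).
\]
Let the Euclidean triangle with vertices $0,1,z$ have the angles $\beta$ at $1$ and $\beta'$ at $z$.
Kummer's formula for $\im\mathrm{Li}_2$ and the sine law give
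\[
\pi\phi(z)=\Omega(\beta)+\Omega(\beta')-\Omega(\beta+\beta'),\qquad
\Omega(t)=2\cL(t)+t\log\sin t .
\]
For $z$ as in \eqref{cz}, Delambre's analogies give
\[
1-z=\frac{\e^{-\ri\beta_3}\sin\frac{\theta_3}2}{\cos\frac{\theta_1}2\cos\frac{\theta_2}2},\qquad
1+c^2\bar z=\frac{\e^{-\ri\beta_1}\cos\frac{\theta_3}2}{\sin\frac{\theta_1}2\cos\frac{\theta_2}2}.
\]
Thus $(\beta,\beta')=(\beta_3,\beta_0)$ for $z$, and $(\beta,\beta')=(\beta_1,\beta_2)$ for $-c^2\bar z$.
Now $\beta_3+\beta_0=\pi-a_3$ and $\beta_1+\beta_2=a_3$, while
$\Omega(\pi-a_3)+\Omega(a_3)=\pi\log\sin a_3$. This yields \eqref{kap}.

\section{Baxter's sign convention}\label{app:w}

The weight of \cite{B86}, as reproduced in \cite[eqs.~(1.1)--(1.4)]{BM01}, is \eqref{W} with $A$ replaced by
$-A$.
The two conventions are related by a change of spin variables.
Reverse the spin at the site $(i,j,k)$ of the cubic lattice whenever $ij+jk+ki$ is odd.
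For the cube whose lowest corner is $(i,j,k)$, this replaces $A$ by $-A$ in \eqref{W} and multiplies the
weight by $(s_0s_2s_1's_3')^{j+k}$.
Each interior spin occurs to an even power in the product of these signs.
Hence Corollary \ref{co:Z}(c) holds without change in Baxter's convention.
For even $L$ and $M$, the two transfer matrices differ by multiplication on the left and right by signed
permutation matrices, so they have the same norm.

\end{document}
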